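# Minimax Prediction Without Tuning for Every Covariance, Noise Level, and Signal Strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prediction bounds for tuning-free regression typically restrict the correlations, the noise, or the signal, and they do not show that a method is optimal for the problem at hand. We construct a tuning-free LASSO for Gaussian designs that needs none of these restrictions. For every covariance matrix, every signal, and every noise vector independent of the design, its error is within a factor of order $(\log\log p)^2$ of the minimax risk for that covariance, $\ell_1$-norm, and noise level. The comparison includes noiseless data and holds up to a term $\sigma^2\log p/n$ and a constant factor in the sample size. We also prove that no procedure that is ignorant of the covariance achieves a factor of smaller order, whatever its running time. The upper bound extends to other norm penalties.

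**Keywords:** LASSO · tuning parameters · minimax risk · Gaussian width · adaptation

## 1 Introduction

Penalized estimators such as the LASSO (Tibshirani 1996) must be calibrated to the noise, to the correlations among the predictors, and to the size of the signal. The TREX (Lederer and Müller 2015) aims to do this automatically. Bien, Gaynanova, Lederer, and Müller (2018) gave its first prediction bounds, which cover general noise and strongly correlated predictors. These bounds contain an uncontrolled random quantity and require conditions on the signal. The authors call for complete finite-sample guarantees, and they ask whether any estimator admits a theory free of signal-strength assumptions.

We address a strong form of this problem. Consider a statistician who is told the covariance of the predictors, the noise level, and the $\ell_1$-norm of the regression vector, and who has unlimited computing power. How close to this statistician can a single procedure come if it is told nothing?

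For Gaussian designs, we determine the answer up to constants.

- We give a tuning-free, polynomial-time LASSO that loses at most a factor of order $(\log\log p)^2$, for all covariances, signals, and noise levels (Theorem 1).
- We show that every procedure loses a factor of this order on some covariance matrix (Theorem 2). This lower bound uses no complexity assumptions.

Section 2 introduces the estimator, and Section 3 states the guarantees. Section 4 treats general norms, and Section 5 discusses limitations. All proofs are in the Appendix.

### Framework and Notation

We observe
$$Y=X\beta^*+\varepsilon ,$$
where $X\in\mathbb R^{n\times p}$ has independent $\mathcal N(0,\Sigma)$ rows. The matrix $\Sigma$ is unknown and may be singular. The prediction loss of $\hat\beta$ is $\|\hat\beta-\beta^*\|_\Sigma^2$, where $\|v\|_\Sigma^2:=v^\top\Sigma v$.

Our benchmark is the minimax risk
$$\mathfrak M_m(\Sigma,R,\sigma):=\inf_{\tilde\beta}\ \sup_{\|\beta\|_1\le R}\mathbb E\|\tilde\beta-\beta\|_\Sigma^2$$
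for $m$ observations with i.i.d. $\mathcal N(0,\sigma^2)$ noise. Here $\tilde\beta$ may depend on $\Sigma$, $R$, and $\sigma\ge0$.

We write $\|\cdot\|$ for the Euclidean norm, $I(\cdot\,;\cdot)$ for mutual information, and $\mathrm{KL}$ for relative entropy. The vectors $Z,W$ are standard Gaussian. The letters $c,C$, with or without subscripts, denote positive constants, which are absolute unless stated otherwise.

### Related Literature

The square-root LASSO (Belloni et al. 2011) removes the dependence on the noise level. Chetverikov et al. (2021) analyze cross-validation under eigenvalue conditions, and Lederer and Vogt (2021) estimate the effective noise. Dalalyan et al. (2017) show that correlations can improve the LASSO's rates. Minimax optimality over $\ell_1$-balls is known for regular designs and in the worst case over designs (Raskutti et al. 2011; Bellec 2019).

The closest statistical result is due to Zhang (2013). For every *fixed* design and known $\sigma$ and $R$, he obtains an estimator within $O(\sqrt{\log p})$ of the minimax risk and a polynomial-time estimator within $O(\log p)$. His adaptation to $R$ costs an additional $\sigma^2\sqrt{\log n/n}$. Neykov (2026) obtains efficient estimators for symmetric norms under well-conditioned covariances, with logarithmic losses.

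For general covariances, upper bounds on least-squares methods are expressed through Gaussian widths (Lecué and Mendelson 2013; Zhou et al. 2021). See Lecué and Shang (2026) for instance-dependent LASSO rates. Minimax rates are instead governed by local entropy (Mendelson 2017; Neykov 2023), and the two quantities can be far apart.

The closest geometric result is due to Milman and Szarek (2000); see also Artstein et al. (2004). It concerns the convex hull of $2^k$ points in a ball of radius $D$. If this hull is covered by $2^k$ unit balls, then its intersection with the unit ball has Gaussian width $O((\log D)^3\sqrt k)$. Our Theorem 3 is of this type, but its hypothesis is local and its bound does not involve the radius.

## 2 A LASSO Calibrated on a Decoy Response

The TREX and related methods calibrate the penalty to $\|X^\top\varepsilon\|_\infty$. This quantity records how well a single predictor can imitate the noise. We measure instead how well *combinations* of predictors can imitate it.

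Let $\mathbf 1=(1,\dots,1)^\top\in\mathbb R^n$. The vectors $X^\top\mathbf 1/\sqrt n$ and $X^\top\varepsilon/\|\varepsilon\|$ have the same distribution whenever $\varepsilon\neq0$ is independent of $X$. Hence $\mathbf 1$ can serve as a decoy for the noise, as could any fixed vector of the same length. Define
$$t_k:=\min\Big\{\|v\|_1:\ \|\mathbf 1-Xv\|^2\le n-\frac k{16}\Big\},\qquad \lambda_k:=\frac{k}{32\,t_k^2},\tag{1}$$
with $\lambda_k:=0$ if the constraint is infeasible. The *calibrated LASSO* is any solution
$$(\hat\beta,\hat k)\in\operatorname*{arg\,min}_{\beta,\ k}\Big\{\Big(1+\frac{32k}{n}\Big)\|Y-X\beta\|^2+\lambda_k\|\beta\|_1^2\Big\},\tag{2}$$
where $\beta\in\mathbb R^p$ and $k$ ranges over the integers between $k_1:=\lceil8\log(2p)\rceil$ and $n/100$.

The estimator depends only on $(Y,X)$ and requires $O(n)$ convex programs. By the KKT conditions, it is a LASSO solution with a data-dependent penalty.

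The ingredients of (2) have precedents. Complexity estimation from artificial noise appears in Koltchinskii (2006), multiplicative penalties for unknown variance in Baraud et al. (2009), and the squared $\ell_1$-penalty in Yu and Bien (2019).

## 3 Theoretical Guarantees

### 3.1 Review of Slow-Rate Bounds

For a fixed design, the LASSO with objective $\|Y-X\beta\|^2+2\lambda\|\beta\|_1$ and $\lambda\ge\|X^\top\varepsilon\|_\infty$ has in-sample loss at most $4\lambda\|\beta^*\|_1/n$. The slow-rate bound of Bien et al. (2018) for the TREX has the same form, with the uncontrolled quantity $\|X^\top(Y-X\hat\beta)\|_\infty$ entering in place of $\lambda$.

Such bounds allow for any correlations, but they can be far from optimal. If all predictors coincide and have unit variance, for example, they are of order $\sigma\|\beta^*\|_1/\sqrt n$, while the minimax risk is $O(\sigma^2/n)$. We therefore compare with the minimax risk directly.

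### 3.2 Bounds for the Calibrated LASSO

**Assumption 1.** *The noise $\varepsilon$ is independent of $X$, $p\ge16$, and $n\ge C_0\log p$ for a sufficiently large absolute constant $C_0$.*

The entries of $\varepsilon$ may be dependent, heteroscedastic, heavy-tailed, or deterministic. Nothing is assumed about $\Sigma$ or $\beta^*$.

**Theorem 1.** *There are absolute constants $c_0,C$ with the following property. Let Assumption 1 hold, let $\sigma\ge0$, and set $\mathfrak M:=\mathfrak M_{\lfloor c_0n\rfloor}(\Sigma,\|\beta^*\|_1,\sigma)$. With probability at least $1-C/p-\mathbb P(\|\varepsilon\|^2>2n\sigma^2)$,*
$$\|\hat\beta-\beta^*\|_\Sigma^2\le C\Big((\log\log p)^2\,\mathfrak M+\frac{\sigma^2\log p}{n}\Big).$$
*If $\mathfrak M^+:=\mathfrak M+\sigma^2\log p/n$ satisfies $\mathfrak M^+\log\log p\le c_0\sigma^2$, then the right-hand side can be replaced by $C\,\mathfrak M^+\log\log p$.*

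The additive term is the usual cost of locating one nonzero coefficient, and it vanishes for noiseless data. The theorem holds for all signal strengths. For Gaussian designs, it thus answers the question of Bien et al. (2018) affirmatively.

The factor $(\log\log p)^2$ cannot be improved by any method.

**Theorem 2.** *For every $c\in(0,1]$, there are $c'>0$ and $p_0$, depending only on $c$, such that the following holds. Let $p\ge p_0$, $\log p\le n\le\sqrt p$, and $\varepsilon\sim\mathcal N(0,\mathrm I_n)$. Consider any procedure that maps $(Y,X)$ to a predictor $\hat f:\mathbb R^p\to\mathbb R$. Then there are $\Sigma$ and $\beta^*$ with $\|\beta^*\|_1=1$ such that, with probability at least $1/2$,*
$$\mathbb E_{x\sim\mathcal N(0,\Sigma)}\big(\hat f(x)-x^\top\beta^*\big)^2\ \ge\ c'(\log\log p)^2\Big(\mathfrak M_{\lfloor cn\rfloor}(\Sigma,1,1)+\frac{\log p}{n}\Big).$$

The procedure in Theorem 2 may be randomized, may output a nonlinear predictor, and may use the true noise level and $\ell_1$-norm. It lacks only $\Sigma$.

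Together, the two theorems show that for $C_0\log p\le n\le\sqrt p$, the worst-case price of an unknown covariance is of order $(\log\log p)^2$. The calibrated LASSO pays this price and no more, although it does not know the noise level or the signal strength either.

### 3.3 The Underlying Inequality

For a compact convex set $K\subset\mathbb R^d$, let $\Pi_K$ be the Euclidean projection onto $K$, and set
$$\mathfrak m(K):=\inf_{\hat\mu}\sup_{\mu\in K}\mathbb E\|\hat\mu(\mu+Z)-\mu\|^2 .$$

**Theorem 3.** *Let $K=\operatorname{conv}S$, where $S=-S$ has at most $N$ points and $N\ge16$. If $k\ge\max\{\mathfrak m(K),\log N\}$, then*
$$\mathbb E\|\Pi_KZ\|^2\le4k\qquad\text{and}\qquad\mathbb E\langle\Pi_KZ,Z\rangle\le Ck\log\log N .$$
*Consequently, for all $u>0$,*
$$\mathbb E\sup\{\langle h,Z\rangle:\ h\in K,\ \|h\|\le u\}\le2u\sqrt k+Ck\log\log N .\tag{3}$$

The proof asks how strongly a random vertex can correlate with $Z$ if it carries at most $\eta$ nats of information about $Z$. Each doubling of $\eta$ gains $O(k)$ on average, and only $O(\log\log N)$ doublings matter.

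Theorem 3 also applies to fixed designs.

**Corollary 1.** *Let $X$ be deterministic, $p\ge16$, and $\varepsilon\sim\mathcal N(0,\sigma^2\mathrm I_n)$. Let $\mathfrak M^X$ be the minimax risk over $\|\beta\|_1\le R$ for the loss $\|X(\cdot-\beta)\|^2/n$. Then least squares constrained to this ball has maximal risk at most $C(\mathfrak M^X+\sigma^2\log p/n)\log\log p$.*

## 4 Extensions to General Norm Penalties

Let $\Omega$ be a norm on $\mathbb R^p$. We require only that its unit ball be close to a polytope.

**Assumption 2.** *There is a set $S=-S$ with at most $N$ points, $N\ge16$, such that $\operatorname{conv}S\subset\{\Omega\le1\}\subset2\operatorname{conv}S$.*

Replace $\|\cdot\|_1$ by $\Omega$ in (1), in (2), and in the definition of $\mathfrak M_m$, and set $k_1:=\lceil8\log N\rceil$.

**Theorem 4.** *Under Assumption 2, Theorem 1 holds for this estimator, with $\Omega(\beta^*)$ in place of $\|\beta^*\|_1$ and with $N$ in place of $p$ throughout, including in Assumption 1.*

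Theorem 1 is the case $N=2p$. Standard nets of spheres give two further examples.

- For the group LASSO with $G$ groups of size at most $b$, one can take $N=4G\,5^b$.
- For the nuclear norm on $d_1\times d_2$ matrices, one can take $N=2\cdot9^{d_1+d_2}$. The factor is then of order $\log^2(d_1+d_2)$ for every covariance.

## 5 Discussion

Over $\ell_1$-balls, one convex method is optimal across all Gaussian designs, up to a factor that no method can avoid. Since $\Sigma$ can be learned from unlabeled data, the results also quantify the most that such data can contribute.

There are several limitations. The calibration uses Gaussian rows and independence between design and noise. The benchmark has a constant fraction of the sample. The numerical constants are not optimized, and $p_0$ in Theorem 2 is very large. The benchmark class is the $\ell_1$-ball, so we make no claim about fast rates under exact sparsity. Finally, Theorem 2 uses a noise variance comparable to the minimax risk, and we have not determined the best factor at each noise level.

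## Appendix A Proof of a Generalization of Theorem 1

We prove Theorem 4, using Theorem 3, which is proved in Appendix B. Write $R:=\Omega(\beta^*)$.

### A.1 An oracle inequality

For $\xi\sim\mathcal N(0,\Sigma)$, define
$$w(r):=\mathbb E\sup\{\xi^\top v:\ \Omega(v)\le1,\ \|v\|_\Sigma\le r\},\qquad\kappa_k:=\inf\{r>0:\ w(r)\le r\sqrt k\}.$$
The function $w$ is bounded, concave, and continuous, with $w(0)=0$. The numbers $\kappa_k$ are nonincreasing in $k$.

Let $T_k$ be the unit ball of the seminorm $\|v\|_{(k)}:=\max\{\|v\|_\Sigma,\kappa_k\Omega(v)\}$. Then $\mathbb E\sup_{T_k}\xi^\top v\le\sqrt k$, with equality if $\kappa_k>0$.

**Lemma 1.** *Let $n\ge51200\,k_1$. With probability at least $1-C/N$, for all integers $j$ with $k_1\le j\le n/51200$,*
$$\|\hat\beta-\beta^*\|_\Sigma^2\le2^{17}\,\frac jn\,\frac{\|\varepsilon\|^2}{n}+4\kappa_j^2R^2 .$$

*Proof.* We condition on $\varepsilon$ and set $k_2:=\lfloor n/100\rfloor$. Let $G$ be a standard Gaussian matrix with $n$ rows, and let $T$ be a symmetric subset of the Euclidean unit ball. The comparison theorems of Slepian and Gordon (1988) give, for either sign,
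$$\mathbb E\sup_{z\in T}\pm\big(\|Gz\|-\sqrt n\|z\|\big)\le\mathbb E\sup_{z\in T}\langle z,Z\rangle+3 .$$

Apply this to $T=\Sigma^{1/2}T_{k_2}$ and use Gaussian concentration. The following statements then hold for all $v$, all integers $k\in[k_1,k_2]$, and both $e\in\{\varepsilon,\mathbf 1\}$:

(a) $\big|\|Xv\|-\sqrt n\|v\|_\Sigma\big|\le\frac14\sqrt n\,\|v\|_{(k_2)}\le\frac14\sqrt n\,\|v\|_{(k)}$;

(b) $e^\top Xv\le2\sqrt k\,\|e\|\,\|v\|_{(k)}$;

(c) if $\kappa_k>0$, then $\max_{v\in T_k}\mathbf 1^\top Xv\ge\frac12\sqrt{nk}$.

The failure probability is at most $2e^{-n/200}+\sum_{k\ge k_1}(2e^{-k/2}+e^{-k/8})\le C/N$.

By (a), $\|Xv\|^2\ge\frac n2(\|v\|_{(k)}^2-\kappa_k^2\Omega(v)^2)$. Indeed, either the right-hand side is zero or $\|v\|_{(k)}=\|v\|_\Sigma$. By (b), $2e^\top Xv\le\frac n4\|v\|_{(k)}^2+16k\|e\|^2/n$. Hence
$$\|e-Xv\|^2\ge\Big(1-\frac{16k}n\Big)\|e\|^2+\frac n4\|v\|_\Sigma^2-\frac n2\kappa_k^2\Omega(v)^2 .\tag{4}$$

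We claim that
$$\lambda_k\ge2n\kappa_k^2\quad(k_1\le k\le k_2)\qquad\text{and}\qquad\lambda_{512j}\le\frac n2\kappa_j^2 .\tag{5}$$
For the first inequality, assume $\kappa_k>0$, and take the maximizer $v$ in (c). By (a), $\|Xv\|\le2\sqrt n$. For $\alpha:=\frac18\sqrt{k/n}$, this gives $\|\mathbf 1-\alpha Xv\|^2\le n-k/16$, so $t_k\le\alpha/\kappa_k$.

For the second inequality, let $v$ be feasible for $t_{512j}$. Then (4) at level $j$ gives $n-32j\ge n-16j-\frac n2\kappa_j^2\Omega(v)^2$, that is, $16j/\Omega(v)^2\le\frac n2\kappa_j^2$. This proves (5).

Now let $F$ be the objective in (2), $k^*:=512j$, and $v:=\hat\beta-\beta^*$. With $k:=\max\{\hat k,k^*\}$, we have $\kappa_k\Omega(v)\le\kappa_{\hat k}\Omega(\hat\beta)+\kappa_{k^*}R$. Multiply (4), for $e=\varepsilon$, by $1+32\hat k/n\in[1,2]$, and use (5) to obtain
$$F(\hat\beta,\hat k)\ge\Big(1-\frac{32k^*}n\Big)\|\varepsilon\|^2+\frac n4\|v\|_\Sigma^2-\lambda_{k^*}R^2 .$$
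On the other hand,
$$F(\hat\beta,\hat k)\le F(\beta^*,k^*)=\Big(1+\frac{32k^*}n\Big)\|\varepsilon\|^2+\lambda_{k^*}R^2 .$$
Combining the two displays with (5) proves the lemma. ∎

### A.2 From the minimax risk to packing numbers

We use the I-MMSE identity of Guo et al. (2005). If $\Xi$ is bounded and independent of $W$, then $J(t):=I(\Xi;t\Xi+W)$ satisfies
$$tJ'(t)=\mathbb E\big\|t\Xi-\mathbb E[t\Xi\mid t\Xi+W]\big\|^2 .$$

The next lemma shows that a self-similar prior reveals little about each of its components, however small the noise is. Self-similar inputs have been used in information theory by Wu et al. (2015).

**Lemma 2.** *Let $K\ni0$ be compact and convex, let $\sigma>0$, and let $A$ be a square-integrable random matrix independent of $W$. Suppose that for every random $\mu\in K$ independent of $(A,W)$, the vector $A\mu$ can be estimated from $(A,A\mu+\sigma W)$ with mean squared error at most $k\sigma^2$.*

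*Let $B_0,B_1,\dots$ be i.i.d. and independent of $(A,W)$, let $\zeta$ be a map into $K$, and let $\alpha\in(0,1)$. Set*
$$\Xi:=(1-\alpha)\sum_{j\ge0}\alpha^j\zeta(B_j),\qquad D:=(A,A\Xi+\sigma W).$$
*Then $I(B_j;D)\le k\log(1/\alpha)$ for every $j$.*

*Proof.* Let $J(t):=I(\Xi;tA\Xi+\sigma W\mid A)$. For $t\le1$, we have $t\Xi\in K$, so the I-MMSE identity gives $tJ'(t)\le k$.

Given $B_0,\dots,B_{j-1}$, the remaining part of $\Xi$ is distributed as $\alpha^j\Xi$. Independence and the chain rule therefore give
$$I(B_j;D)\le I(B_j;D\mid B_0,\dots,B_{j-1})=J(\alpha^j)-J(\alpha^{j+1})\le k\log(1/\alpha).\qquad∎$$

**Lemma 3.** *Let $K_R:=\Sigma^{1/2}\{\Omega\le R\}$, $\rho^2>\mathfrak M_m(\Sigma,R,\sigma)$, and $k\ge\max\{1,(m+1)\min(1,\rho^2/\sigma^2)\}$, where the minimum is $1$ if $\sigma=0$. Set $r:=8\rho$.*

*(i) For $a\ge1$, every $r$-separated set $T\subset K_R$ of diameter at most $ar$ has at most $(8a)^{2k}$ points.*

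*(ii) $\mathfrak m(\sqrt k\,K_R/\rho)\le C_1k$.*

*Proof.* (i) Let $A$ be a standard Gaussian matrix with $m+1$ rows $g_i$. From any $m$ rows and the corresponding entries of $A\mu+\sigma W$, we can estimate every $\mu\in K_R$ with risk at most $\rho^2$.

The entry $g_i^\top\mu$ can thus be estimated from the other rows with mean squared error at most $\rho^2$. It can also be estimated by the $i$th response, with error $\sigma^2$. Hence Lemma 2 applies if $\sigma>0$. If $\sigma=0$, its conclusion holds with $k=m+1$ at every positive noise level. It then holds at level zero by lower semicontinuity of mutual information.

Let the $B_j$ be uniform on $T$, let $\zeta$ be the identity, and let $\alpha:=1/(8a)$. Then $\|\Xi-B_0\|\le r/8$. By Markov's inequality, the estimator is within distance less than $3r/8$ of $\Xi$ with probability at least $8/9$. On this event, it identifies $B_0$. Fano's inequality gives $\frac89\log|T|\le k\log(8a)+\log2$, which implies (i).

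(ii) Let $T$ be a maximal $r$-separated subset of $K_R$. Observe $\mu+\tau Z$ with $\tau:=\rho/\sqrt k$, and let $\hat t$ be the nearest point of $T$. Choose $t_0\in T$ with $\|t_0-\mu\|\le r$.

Let $a\ge2$ be an integer, and let $t\in T$ satisfy $ar\le\|t-\mu\|<(a+1)r$. The event $\hat t=t$ requires $2\tau\langle Z,t-t_0\rangle\ge\frac34a^2r^2$. Since $\|t-t_0\|\le2ar$, this event has probability at most $e^{-a^2k}$. By (i), there are at most $(16(a+1))^{2k}$ such points. Summing over $a$ gives $\mathbb E\|\hat t-\mu\|^2\le Cr^2$. Rescaling by $\tau$ proves (ii). ∎

### A.3 Proof of Theorem 4

If $R=0$, apply Lemma 1 with $j=k_1$. Otherwise, let $m:=\lfloor c_0n\rfloor$, $\rho^2>\mathfrak M$, $\ell:=\log\log N$, and
$$k:=\max\{(m+1)\min(1,\rho^2/\sigma^2),\ \log N\},\qquad\tau:=\rho/\sqrt k .$$

The polytope $K:=R\,\Sigma^{1/2}\operatorname{conv}(S)/\tau$ satisfies $K\subset K_R/\tau\subset2K$. Lemma 3 gives $\mathfrak m(K)\le C_1k$, where we may assume $C_1\ge1$. Applying (3) and rescaling yields
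$$R\,w(r/R)\le C_2\sqrt k\,(r+\rho\ell)\qquad\text{for all }r>0 .$$
For $j\ge4C_2^2k$ and $r:=2C_2\rho\ell\sqrt{k/j}$, the right-hand side is at most $r\sqrt j$. Thus $R\kappa_j\le r$.

Let $C_3:=\max\{4C_2^2,9\}$. On the event of Lemma 1, and if $\|\varepsilon\|^2\le2n\sigma^2$, we obtain
$$\|\hat\beta-\beta^*\|_\Sigma^2\le C\Big(\frac{\sigma^2j}{n}+\frac{\rho^2\ell^2k}{j}\Big)\qquad\text{for all integers }j\in[C_3k,\ n/51200].$$

Note that $\sigma^2k/n\le\rho^2+\sigma^2\log N/n$. If $c_0$ is small enough and $C_0$ large enough, then $j=\lceil C_3k\rceil$ is admissible. This choice gives the first bound as $\rho^2\downarrow\mathfrak M$.

Under the additional condition of the theorem, with $\sigma>0$ and $\rho^2$ close to $\mathfrak M$, the choice $j=\lceil C_3k\ell\rceil$ is admissible and gives the second bound. If $\sigma=0$, that condition forces $\mathfrak M=0$, and the first bound suffices. ∎

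## Appendix B Proofs of Theorem 3 and Corollary 1

Information-theoretic treatments of Gaussian widths appear in Liu (2025), Pathak and Zhivotovskiy (2026), and Zadik (2026). Step 1 below adapts the observation of Kur et al. (2023) that the variance of least squares is of minimax order. Step 3 is a version of a bound of Zhang (2013).

We use the transportation inequality $W_2^2(\nu,\gamma)\le2\,\mathrm{KL}(\nu\|\gamma)$ for the standard Gaussian law $\gamma$ (Talagrand 1996). Apply it to the conditional laws of $Z$ given a random variable $U$. On an extended probability space, this yields a standard Gaussian vector $Z'$ that is **independent of $U$** and satisfies
$$\mathbb E\|Z-Z'\|^2\le2I(U;Z).\tag{6}$$
In particular, for every square-integrable $f(U)$,
$$\mathbb E\langle f(U),Z\rangle\le\big(2I(U;Z)\,\mathbb E\|f(U)\|^2\big)^{1/2}.\tag{7}$$

**Step 1: A variance bound.** Let $f:\mathbb R^d\to K$ satisfy $\mathbb Ef(Z)=0$ and
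$$\mathbb E\|f(Z)-f(Z')\|^2\le\mathbb E\|Z-Z'\|^2\tag{8}$$
for every coupling of two standard Gaussian vectors. We claim that $\nu:=\mathbb E\|f(Z)\|^2\le4k$.

Let $U:=f(Z)/\sqrt2+W$. Then $I(U;Z)\le\nu/4$. For $Z'$ as in (6), we have $\mathbb E[f(Z')\mid U]=0$, so (8) gives $\mathbb E\|\mathbb E[f(Z)\mid U]\|^2\le\nu/2$.

Since $f(Z)/\sqrt2\in K$ and $\mathfrak m(K)\le k$, we also have $\mathbb E\|f(Z)-\mathbb E[f(Z)\mid U]\|^2\le2k$. Hence $\nu\le\nu/2+2k$, as claimed.

The map $\Pi_K$ is odd and 1-Lipschitz, so this proves the first assertion of the theorem.

**Step 2: An information-constrained problem.** Choose a measurable kernel $Q_0$ from $\mathbb R^d$ to $S$ such that $Q_0(z)$ has mean $\Pi_Kz$. Set $\theta:=\mathbb EQ_0(Z)$. This distribution on $S$ has mean zero.

For a pair $(s,Z)$ with $s\sim\theta$, write $f(Z):=\mathbb E[s\mid Z]$, and define
$$\Phi(\eta):=\max\Big\{\mathbb E\langle f(Z),Z\rangle-\tfrac12\mathbb E\|f(Z)\|^2:\ s\sim\theta,\ I(s;Z)\le\eta\Big\}.$$
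The feasible kernels form a nonempty, closed, bounded, convex subset of $L^2(\gamma;\mathbb R^S)$, and the objective is concave and continuous. The maximum is therefore attained, by a kernel $Q_\eta$ with mean map $f_\eta$.

The function $\Phi$ is nonnegative and nondecreasing. It equals a constant $\Phi^*$ for $\eta\ge\log N$. Using $Q_0$ and Step 1, we find
$$\mathbb E\langle\Pi_KZ,Z\rangle\le\Phi^*+2k .\tag{9}$$

We now verify (8) for $f_\eta$. Given a coupling $(Z,Z')$, draw $s$ from $Q_\eta(Z')$. The pair $(s,Z)$ is feasible by data processing. First-order optimality gives
$$\mathbb E\langle f_\eta(Z')-f_\eta(Z),\,Z-f_\eta(Z)\rangle\le0 .$$
Adding the same inequality with $Z$ and $Z'$ exchanged yields
$$\mathbb E\|f_\eta(Z)-f_\eta(Z')\|^2\le\mathbb E\langle f_\eta(Z)-f_\eta(Z'),Z-Z'\rangle ,$$
which implies (8). By Step 1,
$$\mathbb E\|f_\eta(Z)\|^2\le4k\qquad\text{for all }\eta .\tag{10}$$

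**Step 3: $\Phi(1)\le15k$.** Let $q:=\lfloor2k\rfloor+1\le3k$. We show that some subspace $V$ of dimension at most $q$ satisfies $\delta:=\max_{s\in S}\operatorname{dist}(s,V)\le\pi q$.

This is trivial if $S$ spans at most $q$ dimensions. Otherwise, choose $s_1,\dots,s_q\in S$ whose Gram matrix $G$ has maximal determinant, and let $V$ be their span. By maximality, each $s_j$ has distance at least $\delta$ from the span of the others. Hence $\operatorname{tr}G^{-1}\le q/\delta^2$.

The set $K$ contains all sums $\sum_ja_js_j$ with $|a_j|\le1/q$. Give the $a_j$ independent squared-cosine priors on $[-1/q,1/q]$, each with Fisher information $\pi^2q^2$. The van Trees inequality (Gill and Levit 1995) states that the Bayes error matrix for $a$ dominates $(G+\pi^2q^2\mathrm I)^{-1}$. With Jensen's inequality, this gives
$$k\ge\operatorname{tr}\big[G(G+\pi^2q^2\mathrm I)^{-1}\big]\ge\frac{q}{1+\pi^2q^2/\delta^2}.$$
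Since $q>2k$, it follows that $\delta\le\pi q$.

Now split the objective of Step 2 along $V$ and $V^\perp$. The first part is at most $q/2$. By (7), the second part is at most $\sqrt2\,\delta$ when $I(s;Z)\le1$. Thus $\Phi(1)\le15k$.

**Step 4: Independent vertices that are all correlated with $Z$.** Fix $0<\eta\le4k$, and let $M:=\lceil4k/\eta\rceil$, so that $M\eta\le8k$. We construct blocks $B_j=(s_{j1},\dots,s_{jM})$ for $j=0,1,\dots$, one vertex at a time.

Let $U$ denote all vertices constructed so far. Take $Z'$ as in (6), and draw the next vertex $s$ of block $j$ from $Q_{2^{-j}\eta}(Z')$, using fresh randomness. Then $s\sim\theta$, and $s$ is independent of $U$. Moreover,
$$I(s;Z\mid U)\le I(s;Z,U)\le I(s;Z')\le2^{-j}\eta .$$

The vertices are therefore **exactly i.i.d.** with law $\theta$. By the chain rule, their total information about $Z$ is at most $2M\eta\le16k$. In particular, $\mathbb E\|Z-Z'\|^2\le32k$ at every stage.

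For each vertex $s$ of block $j$, Cauchy–Schwarz and (10) now give
$$\mathbb E\langle s,Z\rangle=\mathbb E\langle f_{2^{-j}\eta}(Z'),Z\rangle\ge\Phi(2^{-j}\eta)-12k,\qquad\mathbb E\|\mathbb E[s\mid Z]\|^2\le4k .\tag{11}$$

**Step 5: Compression.** With $W$ independent of everything else, define
$$\Xi:=\sum_{j\ge0}\frac{2^{-j-1}}M\sum_{l=1}^Ms_{jl}\in K,\qquad D:=\Xi+W,\qquad\hat\Xi:=\mathbb E[\Xi\mid D].$$
Then $\mathbb E\|\Xi-\hat\Xi\|^2\le k$. Lemma 2, with $A=\mathrm I$, $\sigma=1$, and $\alpha=1/2$, gives $I(B_j;D)\le k$.

Given $D$, draw a new vertex $s'$ from the mixture
$$\sum_{j,l}\frac{2^{-j-1}}M\,\mathbb P(s_{jl}\in\cdot\mid D),$$
using fresh randomness. Then $s'\sim\theta$ and $\mathbb E[s'\mid Z]=\mathbb E[\hat\Xi\mid Z]$. Data processing, convexity of relative entropy, and independence within the blocks give
$$I(s';Z)\le I(s';D)\le\sum_{j,l}\frac{2^{-j-1}}MI(s_{jl};D)\le\sum_j\frac{2^{-j-1}}MI(B_j;D)\le\frac kM\le\frac\eta4 .$$

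The error $\Xi-\hat\Xi$ is a function of the vertices and $W$. By (7), $\mathbb E\langle\Xi-\hat\Xi,Z\rangle\le\sqrt{32}\,k\le6k$. By (11) and the triangle inequality in $L^2$, we also have $\mathbb E\|\mathbb E[s'\mid Z]\|^2\le(2\sqrt k+\sqrt k)^2=9k$.

Using $(s',Z)$ as a candidate in Step 2 yields
$$\Phi(\eta/4)\ge\sum_{j\ge0}2^{-j-1}\Phi(2^{-j}\eta)-23k .\tag{12}$$

**Step 6: Summation.** Let $\phi_a:=\Phi(2^a)$ and $b:=\lceil\log_2\log N\rceil+1$. Then $2^b\le4k$ and $\phi_{b-1}=\phi_b=\Phi^*$. Summing (12) over $\eta=2^1,\dots,2^b$ gives
$$\sum_{j\ge0}2^{-j-1}\sum_{a=1}^b(\phi_{a-j}-\phi_{a-2})\le23kb .$$

The inner sum telescopes. It is at least $2(\Phi^*-\phi_0)$ for $j=0$, nonnegative for $j\in\{1,2\}$, and at least $-(j-2)\Phi^*$ for $j\ge3$. Since $\sum_{j\ge3}(j-2)2^{-j-1}=1/4$, we obtain
$$\tfrac34\Phi^*\le\phi_0+23kb .$$
Together with Step 3 and (9), this proves the second assertion.

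Finally, write $x:=\Pi_KZ$. Every $h\in K$ satisfies $\langle h,Z-x\rangle\le\langle x,Z-x\rangle$. Hence $\langle h,Z\rangle\le\|h\|\|x\|+\langle x,Z\rangle$, which gives (3). ∎

*Proof of Corollary 1.* The case $\sigma=0$ is trivial. Otherwise, let $K:=\{X\beta/\sigma:\|\beta\|_1\le R\}$, $Z:=\varepsilon/\sigma$, and $x:=\Pi_KZ$. The rescaled error $h$ of constrained least squares lies in $2K$ and satisfies
$$\|h\|^2\le\langle h,Z\rangle\le\tfrac12\|h\|^2+\tfrac12\|x\|^2+2\langle x,Z-x\rangle .$$
Thus $\|h\|^2\le4\langle x,Z\rangle$. Apply Theorem 3 with $N=2p$. ∎

## Appendix C Proof of Theorem 2

We hide a common factor along random paths in a forest. The forest is modeled on the critical tree operators of Lifshits (2012). The second-moment calculation is of the kind used by Arias-Castro et al. (2008). Lower bounds that perturb an unknown covariance appear, for example, in Cai and Guo (2017).

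**Construction.** Let $i_l:=2^l$, and let $L$ be the largest integer with $9^{i_L}\le\sqrt p$. Then $L\asymp\log\log p$ and $i_1+\dots+i_L\le n$.

Take a forest with $n$ roots at level $0$, in which each node at level $l-1$ has $3^{i_l}$ children, for $l=1,\dots,L$. Level $l$ has at most $n9^{i_l}$ nodes, so there are at most $p$ leaves. Each leaf indexes a predictor, and any remaining predictors are zero.

Write $u_l(j)$ for the ancestor of leaf $j$ at level $l$, and $l(u)$ for the level of a node $u$. Let $A$ have rows indexed by the non-root nodes and columns
$$A_j:=\sum_{l=1}^L\sqrt{n/i_l}\;e_{u_l(j)},$$
where the $e_u$ are the coordinate vectors.

Choose one leaf under each root, uniformly and independently, and call this selection $\omega$. Set $h_u:=\sqrt{i_{l(u)}/(8n)}$ for non-root nodes on the selected paths and $h_u:=0$ elsewhere. The predictor vector is
$$x:=A^\top\xi,\qquad\xi:=g+Uh,$$
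where $g$ is a standard Gaussian vector and $U\sim\mathcal N(0,1)$ is independent of $g$. Thus $\Sigma=A^\top(\mathrm I+hh^\top)A$.

Let $\beta^*$ equal $1/n$ on the selected leaves and zero elsewhere, and set $\mu:=A\beta^*$. Then
$$\|\mu\|^2=\sum_l\frac1{i_l}<1,\qquad\Delta:=\langle\mu,h\rangle=\frac L{\sqrt8}.$$
A response has the form $y=\Delta U+\langle\mu,g\rangle+\varepsilon$. Its law is $\mathcal N(0,v^2)$ with $v^2:=\Delta^2+\|\mu\|^2+1$, regardless of $\omega$.

**Step 1: The risk is bounded if $\Sigma$ is known.** Let $\|\beta\|_1\le1$. For each non-root node $u$, set
$$q_u:=\frac n{i_{l(u)}}\sum_{j\text{ below }u}\beta_j,\qquad\bar q_u:=\frac n{i_{l(u)}}\sum_{j\text{ below }u}|\beta_j|,$$
where a leaf counts as lying below itself. Then $(A\beta)_u=\sqrt{i_{l(u)}/n}\;q_u$.

The value of $\bar q$ decreases by a factor of at least two at each step down a path. Therefore,
$$\sum_ui_{l(u)}\min(q_u^2,1)\le n\sum_{j:\beta_j\ne0}|\beta_j|\sum_l\min\big(\bar q_{u_l(j)},1/\bar q_{u_l(j)}\big)\le4n .\tag{13}$$

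Round each $q_u$ toward zero to an integer $z_u$. By (13), the vector $z$ determines $A\beta$ up to Euclidean error $2$, and $\sum_{z_u\ne0}i_{l(u)}\le4n$. Moreover, $\sum_u|z_u|\le n$.

Every such $z$ thus has weight $\prod_{z_u\ne0}e^{-3i_{l(u)}-|z_u|}\ge e^{-13n}$. The total weight of all integer vectors is at most
$$\prod_u\big(1+2e^{-3i_{l(u)}}\big)\le\exp\Big(2n\sum_l(9e^{-3})^{i_l}\Big)\le e^n .$$
Hence at most $e^{14n}$ vectors $z$ occur.

We have $\|\beta\|_\Sigma^2=\|A\beta\|^2+\langle h,A\beta\rangle^2$ and $|\langle h,A\beta\rangle|\le\Delta\le n$. Recording also the integer part of $\langle h,A\beta\rangle$ shows that the $\ell_1$-ball has a $5$-net $T$ in $\|\cdot\|_\Sigma$ with $|T|\le e^{16n}$.

Let $\tilde\beta$ be least squares over $T$, based on $m:=\lfloor cn\rfloor\ge5$ observations with an arbitrary true vector $\beta$ in the ball. Let $\beta_0\in T$ be nearest to $\beta$. Define $\chi$ as the minimum of $\|X(t-\beta)\|/(\sqrt m\,\|t-\beta\|_\Sigma)$ over all $t\in T$ with $\|t-\beta\|_\Sigma>0$. Then
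$$\|\tilde\beta-\beta\|_\Sigma\le\frac{\|X(\beta_0-\beta)\|+2\|\varepsilon\|}{\chi\sqrt m}.$$

The chi-square lower tail and a union bound give $\mathbb P(\chi\le u)\le e^{16n}(\sqrt e\,u)^m$ for all $u>0$. Hence $\mathbb E\chi^{-4}\le C(c)$. By Cauchy–Schwarz,
$$\mathfrak M_m(\Sigma,1,1)\le C(c)\qquad\text{for every }\omega .\tag{14}$$

**Step 2: The data carry little predictive information if $\Sigma$ is unknown.** Let $\mathbb P$ be the law of $2n$ observations $(\xi_i,y_i)$, averaged over $\omega$. Under $\mathbb Q$, let all $\xi_i\sim\mathcal N(0,\mathrm I)$ and all $y_i\sim\mathcal N(0,v^2)$ be independent. We claim that
$$\mathrm{KL}(\mathbb P\|\mathbb Q)\le2n .\tag{15}$$

Adjoin the factors $\mathbf U=(U_1,\dots,U_{2n})$ to the data. Under $\mathbb Q$, let $\mathbf U$ be standard Gaussian and independent of the $\xi_i$, and let $y_i\sim\mathcal N(\Delta U_i,1+\|\mu\|^2)$ given the other variables. This preserves the law of the $(\xi_i,y_i)$. By data processing, it suffices to bound the relative entropy of the enlarged laws, which we split by the chain rule.

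Consider first the responses, given $\mathbf U$ and the $\xi_i$. By convexity, we may condition on $\omega$ as well. Their contribution is then at most $2n\cdot\frac12\log(1+\|\mu\|^2)\le n$.

Consider next the $\xi_i$, given $\mathbf U$. The $n$ trees are conditionally independent. Set $\tau:=\|\mathbf U\|^2/(8n)$ and $I_j:=i_1+\dots+i_j$, with $I_0:=0$. Let $J$ be the deepest level shared by two independent uniform paths in one tree, so that $\mathbb P(J\ge j)=3^{-I_j}$.

The second moment of the likelihood ratio for one tree is $\mathbb E_Je^{\tau I_J}$. Its relative entropy is therefore at most
$$\log\mathbb E_Je^{\tau I_J}\le(\tau-\tfrac12)_+I_L+\log\sum_{j\ge0}\Big(\frac{\sqrt e}3\Big)^{I_j}\le n(\tau-\tfrac14)^2+\log2 .$$
Since $\mathbb E\tau=1/4$ and $\operatorname{Var}\tau=1/(16n)$, the right-hand side has expectation less than $1$. Summing over the trees proves (15).

**Step 3: Conclusion.** Each $y_i$ has marginal law $\mathcal N(0,v^2)$. The chain rule and (15) thus give
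$$\sum_{i=1}^{2n}I\big(y_i;\ \xi_i,(\xi_{i'},y_{i'})_{i'<i}\big)\le2n .$$
Some index $i>n$ contributes at most $2$. If $\hat f$ is computed from the first $n$ observations, then $I(y_i;\hat f(x_i))\le2$ for this index.

Let $t:=e^{-12}v$. If $y_i$ and $\hat f(x_i)$ were independent, the event $|y_i-\hat f(x_i)|\le t$ would have probability at most $t/v$. Data processing for this event gives
$$\mathbb P\big(|y_i-\hat f(x_i)|\le t\big)\le\frac{2+\log2}{\log(v/t)}<\frac14 .\tag{16}$$

For $p\ge p_0$, we have $t^2\ge8$. Suppose that the prediction loss of $\hat f$ were at most $t^2/8$ with probability greater than $1/2$, averaged over $\omega$. On that event, the conditional second moment of $y_i-\hat f(x_i)$, given $\omega$ and $\hat f$, is at most $t^2/8+1\le t^2/4$. By Markov's inequality, the probability in (16) would then exceed $3/8$, which is a contradiction.

Hence, for some $\omega$, the loss exceeds $t^2/8\ge e^{-24}L^2/64$ with probability at least $1/2$. Since $L\asymp\log\log p$ and $\log p/n\le1$, the theorem follows from (14). ∎
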